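\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\upr}{\mathbin{\upharpoonright}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lex}{<_{\rm lex}}
\newcommand{\Rad}{\mathbb R}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\fld}{fld}
\DeclareMathOperator{\Cohen}{Cohen}

\begin{document}

\title{On fresh sets, chain conditions and partitions\\ at an inaccessible cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from a weakly compact cardinal, we construct a model in which an inaccessible cardinal $\kappa$ satisfies $\kappa\to[\kappa]^2_3$ and is not weakly compact. In this model the $\kappa$-chain condition is productive, there are no $\kappa$-Suslin trees, and no $\kappa$-c.c.\ forcing adds a fresh subset to $\kappa$. This answers questions of Erd\H{o}s--Hajnal and of Todor\v{c}evi\'c. Radin forcing is used to obtain the last two properties at an inaccessible which is not Mahlo.
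\end{abstract}

\section{Introduction}

Gitik and Kaplan \cite{GK} studied which iterations of Prikry type forcing notions add fresh subsets to an inaccessible cardinal. Our starting point is their argument from the chain condition.

The following conventions are used.
\begin{enumerate}
\item $\kappa$ always denotes a strongly inaccessible cardinal.
\item $q\geq p$ means that $q$ is stronger than $p$.
\item A forcing is \emph{$\kappa$-closed} if increasing sequences of length less than $\kappa$ have upper bounds. It is \emph{$\kappa$-distributive} if any fewer than $\kappa$ dense open sets have a dense intersection.
\item A forcing is \emph{$\kappa$-Knaster} if every $\kappa$-sequence of conditions has a subsequence of length $\kappa$ of pairwise compatible ones.
\item $A\subseteq^*B$ means that $A\setminus B$ is bounded in $\kappa$.
\end{enumerate}

\begin{definition}[Hamkins \cite{Ham}]
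A set $A\subseteq\kappa$ in an extension of $V$ is \emph{fresh} if $A\notin V$, although $A\cap\alpha\in V$ for every $\alpha<\kappa$.
\end{definition}

By Theorem 4.1 of \cite{GK}, an Easton support iteration of small Prikry type forcings adds no fresh subset to its length $\kappa$, if $\kappa$ is Mahlo. The proof combines the $\kappa$-c.c.\ with the Knaster property. One may ask for which $\kappa$ the chain condition alone is enough. Consider the following statements.
\begin{enumerate}
\item[(a)] $\kappa$ is weakly compact.
\item[(b)] $\kappa\to[\kappa]^2_3$, i.e.\ every $c:[\kappa]^2\to3$ omits a color on $[X]^2$, for some $X\in[\kappa]^\kappa$.
\item[(c)] The $\kappa$-c.c.\ is \emph{productive}, i.e.\ the product of any two $\kappa$-c.c.\ forcings is $\kappa$-c.c.
\item[(d)] There are no $\kappa$-Suslin trees. Equivalently, no $\kappa$-c.c.\ forcing adds a fresh subset to $\kappa$.
\end{enumerate}
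Each of them implies the next one (see Section 4). By Jensen \cite{Jen}, they are all equivalent in $L$.

Whether any of (b), (c), (d) implies (a) in ZFC are old problems. For square bracket relations the problem goes back to Erd\H{o}s and Hajnal \cite{EH}. It is usually posed for the weaker relations with $\kappa$ or $\omega$ colors, see \cite[Chapter 8]{Walks}. For (c) it is due to Todor\v{c}evi\'c, see \cite{Rin}.

There are strong partial results in the positive direction. Todor\v{c}evi\'c \cite{Tod} showed that $\kappa\to[\kappa]^2_\kappa$ implies stationary reflection. Rinot \cite{Rin} showed that if the $\lambda$-c.c.\ is productive for a regular $\lambda>\aleph_1$, then $\lambda$ is weakly compact in $L$.

In the other direction, Kunen \cite{Kun} produced an inaccessible which is not weakly compact, but becomes so after forcing with a Suslin tree. Models of this kind separate several compactness properties from weak compactness, see Cox--L\"ucke \cite{CL} and Lambie-Hanson--Rinot \cite{LR}. They contain a $\kappa$-Suslin tree, so (b), (c) and (d) fail in them. To our knowledge, none of the three statements has been separated from (a) before. We prove the following.

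\begin{theorem}\label{main}
Assume GCH and let $\kappa$ be weakly compact. There is a cofinality preserving generic extension in which GCH holds, $\kappa$ is inaccessible and not weakly compact, and:
\begin{enumerate}
\item For every $\rho<\kappa$ and $c:[\kappa]^2\to\rho$ there is $X\in[\kappa]^\kappa$ such that $c$ takes at most two values on $[X]^2$.
\item Every $\kappa$-c.c.\ forcing is $\kappa$-Knaster. The full support product of fewer than $\kappa$ many $\kappa$-c.c.\ forcings is $\kappa$-c.c.
\item There are no $\kappa$-Suslin trees, and no $\kappa$-c.c.\ forcing adds a fresh subset to $\kappa$.
\end{enumerate}
\end{theorem}

The number two is optimal, since one color would mean weak compactness. By Rinot's theorem, the large cardinal assumption is optimal as well.

The construction rests on Kunen's idea of a generic tree whose branches resurrect weak compactness. Analysing an iteration by means of a further forcing which makes it closed is familiar from Cummings--Foreman--Magidor \cite{CFM}. The reduction to two colors is modelled on Galvin's theorem on colorings of pairs of reals and on Shelah's analogue at a measurable cardinal \cite{Sh}. The new point is that each step of our iteration adds a tree of conditions of the current resurrecting forcing, and the resurrecting forcing is then enlarged so as to add branches to this tree too.

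Section 2 deals with a single coloring. Section 3 contains the iteration and proves the first item of Theorem \ref{main}. The other two items are derived from it in Section 4. In Section 5 we use Radin forcing to obtain (d) at an inaccessible which is not Mahlo.

\section{On colorings and resurrection of weak compactness}

\begin{definition}\label{defQ}
Let $R$ be a forcing. For $E\subseteq R\times R$, let $\fld(E)$ be the set of conditions which occur in a pair from $E$. Call $E$ a \emph{splitting relation} if:
\begin{enumerate}
\item $E$ is nonempty and open, i.e.\ $(r,s)\in E$, $r'\geq r$, $s'\geq s$ imply $(r',s')\in E$.
\item For every $r\in\fld(E)$ there is $(r^0,r^1)\in E$ with $r^0,r^1\geq r$.
\end{enumerate}
Note that $\fld(E)$ is then open.

The forcing $Q(E)$ consists of all functions $\varphi:L\to\fld(E)$ such that $\emptyset\neq L\subseteq{}^\gamma2$ for some $\gamma<\kappa$, and
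$$(\varphi(x),\varphi(y))\in E\quad\text{for all }x\lex y\text{ in }L.$$
For $\varphi'$ with domain $L'\subseteq{}^{\gamma'}2$, set $\varphi'\geq\varphi$ iff
$$\gamma'\geq\gamma,\qquad\{x\upr\gamma\mid x\in L'\}=L,\qquad\varphi'(x)\geq\varphi(x\upr\gamma)\text{ for all }x\in L'.$$
\end{definition}

So a condition is a level of a binary tree, whose nodes are labelled by members of $R$. Such a level has cardinality less than $\kappa$.

\begin{theorem}\label{onestep}
Let $R$ be a $\kappa$-distributive forcing of cardinality $\kappa$. Suppose that $R$ forces that $\kappa$ is weakly compact and that $R$ is still $\kappa$-distributive. Let $\rho<\kappa$ and $c:[\kappa]^2\to\rho$.

Then there are a splitting relation $E$ on $R$ and $k,l<\rho$ with the following property. If $Q(E)$ is $\kappa$-distributive, then it adds a set $X\in[\kappa]^\kappa$ such that $c''[X]^2\subseteq\{k,l\}$.
\end{theorem}

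Say that $A$ \emph{splits} $H$ if both $H\cap A$ and $H\setminus A$ are unbounded in $\kappa$. We need a well known fact.

\begin{lemma}\label{unsplit}
Suppose that $\kappa$ is weakly compact, $H\in[\kappa]^\kappa$, and $A_\xi\subseteq\kappa$ for $\xi<\kappa$. Then some $H'\in[H]^\kappa$ is split by no $A_\xi$.
\end{lemma}

\begin{proof}
For $s\in{}^{<\kappa}2$, let $H_s$ be the set of $\beta\in H$ such that $\beta\in A_\xi\Leftrightarrow s(\xi)=1$ for all $\xi\in\dom(s)$. The sequences $s$ with $H_s$ unbounded form a $\kappa$-tree. Take a cofinal branch $b$ and an increasing sequence of ordinals $\beta_\xi\in H_{b\upr\xi}$. Set $H'=\{\beta_\xi\mid\xi<\kappa\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onestep}]
Set $A_{\alpha,k}=\{\beta>\alpha\mid c(\alpha,\beta)=k\}$. Let $\dot H_0$ be an $R$-name for an unbounded subset of $\kappa$ which is split by no $A_{\alpha,k}$. Since $\rho<\kappa$, there is a name $\dot t$ for a function from $\kappa$ to $\rho$ such that
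$$\Vdash\ \dot H_0\subseteq^*A_{\alpha,\dot t(\alpha)}\text{ for every }\alpha<\kappa.$$
For $s\in R$ and $k<\rho$ define
$$Y(s,k)=\{\alpha<\kappa\mid\exists s'\geq s\ \ s'\Vdash\dot t(\alpha)=k\}.$$
These sets shrink when $s$ is extended, and $\bigcup_{k<\rho}Y(s,k)=\kappa$ for every $s$. There are at most $\kappa$ of them. So let $\dot H$ be a name for an unbounded subset of $\dot H_0$ which none of them splits.

Call a pair $(r,s)\in R\times R$ \emph{$k$-good} if
$$r\Vdash\dot H\subseteq^*Y(s',k)\quad\text{for every }s'\geq s.$$
The set of $k$-good pairs is open.

\begin{claim}\label{good}
Every pair has an extension which is $k$-good for some $k<\rho$.
\end{claim}

\begin{proof}
Given $(r,s)$, let $g\subseteq R$ be generic with $r\in g$, and let $H=\dot H^g$. In $V[g]$, consider the open sets
$$O_k=\{s'\in R\mid H\cap Y(s',k)\text{ is bounded}\},\qquad k<\rho.$$
Their intersection is empty, since the sets $Y(s',k)$, $k<\rho$, cover $\kappa$. Now $R$ is $\kappa$-distributive in $V[g]$, so there are $k$ and $s_1\geq s$ such that $s_1$ has no extension in $O_k$. No $Y(s',k)$ splits $H$, hence $H\subseteq^*Y(s',k)$ for all $s'\geq s_1$. Pick $r_1\geq r$ in $g$ which forces this. Then $(r_1,s_1)$ is $k$-good.
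\end{proof}

Let $E_{k,l}$ be the set of all $(r,s)$ such that $(r,s)$ is $k$-good and $(s,r)$ is $l$-good. By two applications of Claim \ref{good}, $\bigcup_{k,l<\rho}E_{k,l}$ is dense in $R\times R$. So the open sets
$$O_{k,l}=\{r\in R\mid(r,r)\text{ has no extension in }E_{k,l}\}$$
have an empty intersection. By distributivity, there are $k,l<\rho$ and $r^*\in R$ such that $r^*$ has no extension in $O_{k,l}$. Then
$$E=\{(r,s)\in E_{k,l}\mid r,s\geq r^*\}$$
is a splitting relation. Let us check that $E,k,l$ are as required.

Say that $\varphi\in Q(E)$ \emph{accepts} $\alpha$ if $\varphi(y)\Vdash\dot t(\alpha)\in\{k,l\}$ for every $y\in\dom(\varphi)$. This passes to extensions of $\varphi$.

\begin{claim}\label{accept}
Suppose that $\varphi$ accepts every member of a bounded set $z\subseteq\kappa$. Then there are $\beta>\sup(z)$ and $\varphi'\geq\varphi$ such that $\varphi'$ accepts $\beta$ and $c(\alpha,\beta)\in\{k,l\}$ for all $\alpha\in z$.
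\end{claim}

\begin{proof}
Let $L=\dom(\varphi)$. Pick $x\in L$ and $(r^0,r^1)\in E$ with $r^0,r^1\geq\varphi(x)$. Set $s_x=r^1$, and $s_y=\varphi(y)$ for $y\in L\setminus\{x\}$. Set $k_y=l$ if $y\lex x$, and $k_y=k$ otherwise. Then $(r^0,s_y)$ is $k_y$-good for every $y\in L$.

So $r^0$ forces that $\dot H\subseteq^*Y(s_y,k_y)$ for every $y\in L$. Since $r^0\geq\varphi(x)$, it also forces that $\dot H\subseteq^*A_{\alpha,k}\cup A_{\alpha,l}$ for every $\alpha\in z$. Fewer than $\kappa$ sets are involved, so
$$\bigcap_{y\in L}Y(s_y,k_y)\ \cap\ \bigcap_{\alpha\in z}(A_{\alpha,k}\cup A_{\alpha,l})$$
is unbounded. Pick $\beta>\sup(z)$ in this set. For $y\in L$, let $\varphi'(y)\geq s_y$ force $\dot t(\beta)=k_y$. Since $E$ is open, $\varphi'$ is a condition, and it is as desired.
\end{proof}

Suppose now that $Q(E)$ is $\kappa$-distributive, and let $K\subseteq Q(E)$ be generic. In $V[K]$ we choose an increasing sequence $\la\alpha_\xi\mid\xi<\kappa\ra$ such that each $\alpha_\xi$ is accepted by a member of $K$ and all pairs get colors in $\{k,l\}$.

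At stage $\xi$, distributivity implies that $z=\{\alpha_{\xi'}\mid\xi'<\xi\}$ is a bounded set which lies in $V$, and that a single $\varphi\in K$ accepts all its members. The conditions $\varphi'$ as in Claim \ref{accept} are dense above $\varphi$. Pick one in $K$ and let $\alpha_\xi$ be the corresponding $\beta$. Finally, set $X=\{\alpha_\xi\mid\xi<\kappa\}$.
\end{proof}

\section{The iteration}

Let $\Cohen(\kappa)$ be the forcing which adds a Cohen subset to $\kappa$. Suppose that GCH holds and $\kappa$ is weakly compact. Force with the Easton support iteration of $\Cohen(\alpha)$ over the inaccessibles $\alpha<\kappa$. This preserves cofinalities and GCH, and in the extension $\Cohen(\kappa)$ forces that $\kappa$ is weakly compact. This is Silver's lifting argument, as used in \cite[Section 3]{Kun}; see also \cite{Cum}.

So the following theorem gives the model of Theorem \ref{main} and its first item.

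\begin{theorem}\label{iter}
Assume GCH, and suppose that $\Cohen(\kappa)$ forces that $\kappa$ is weakly compact. Then there is a $\kappa$-distributive, $\kappa^+$-c.c.\ forcing of cardinality $\kappa^+$ which forces:
\begin{enumerate}
\item There is a $\kappa$-Aronszajn tree.
\item Every coloring of $[\kappa]^2$ by fewer than $\kappa$ colors takes at most two values on $[X]^2$, for some $X\in[\kappa]^\kappa$.
\end{enumerate}
\end{theorem}

The rest of the section is devoted to the proof.

A \emph{label} is a function $r\in V$ such that $\dom(r)\subseteq\kappa^+\times\kappa$, $|r|<\kappa$, and the values of $r$ lie in ${}^{<\kappa}2$. Set $r'\geq r$ iff $\dom(r')\supseteq\dom(r)$ and $r'(\zeta,i)\supseteq r(\zeta,i)$ for all $(\zeta,i)\in\dom(r)$. The \emph{limit} of an increasing sequence of fewer than $\kappa$ labels is their coordinatewise union.

We define forcings $P_\eta$, $\eta\leq\kappa^+$, by recursion. $P_\eta$ will add trees $T_\zeta\subseteq{}^{<\kappa}2$ for $\zeta<\eta$. In the extension by $P_\eta$, set
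$$R_\eta=\{r\mid r\text{ is a label},\ \dom(r)\subseteq\eta\times\kappa,\ r(\zeta,i)\in T_\zeta\text{ for all }(\zeta,i)\in\dom(r)\}.$$
Thus $R_\eta$ adds $\kappa$ branches to each of these trees. If $\eta<\kappa^+$, we then pick a $P_\eta$-name $\dot E_\eta$ for a splitting relation on $R_\eta$. There always is one, for example $R_\eta\times R_\eta$. The lemmas below hold for any choice of these names. The actual choice is made at the end of the section.

\begin{definition}\label{defP}
A condition $p\in P_\eta$ consists of an ordinal $\gamma^p<\kappa$, a set $a^p\in[\eta]^{<\kappa}$ and a sequence $\la\varphi^p_\zeta\mid\zeta\in a^p\ra$. Each $\varphi^p_\zeta$ is a function whose domain $L^p_\zeta$ is a nonempty subset of ${}^{\gamma^p}2$.

Let $p\upr\zeta$ be obtained by keeping $\gamma^p$ and dropping the coordinates $\geq\zeta$. Let $R(p)$ be the set of labels $r$ with $\dom(r)\subseteq a^p\times\kappa$ and $r(\zeta,i)\in L^p_\zeta$ for all $(\zeta,i)\in\dom(r)$. We require, for every $\zeta\in a^p$:
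\begin{enumerate}
\item $p\upr\zeta\in P_\zeta$ and $\varphi^p_\zeta:L^p_\zeta\to R(p\upr\zeta)$.
\item $p\upr\zeta\Vdash\varphi^p_\zeta\in Q(\dot E_\zeta)$.
\end{enumerate}
Set $q\geq p$ iff $\gamma^q\geq\gamma^p$, $a^q\supseteq a^p$, and $\varphi^q_\zeta\geq\varphi^p_\zeta$ in the sense of Definition \ref{defQ} for every $\zeta\in a^p$.

Given a generic $G$, let $T_\zeta$ be the set of all initial segments of members of the sets $L^p_\zeta$, where $p\in G$ and $\zeta\in a^p$.
\end{definition}

Note that $p$ forces that $L^p_\zeta$ is the level $\gamma^p$ of $T_\zeta$, and that $R(p)\subseteq R_\eta$. Also, if $q\geq p$, then every $r\in R(p)$ has an extension in $R(q)$, since every node of $L^p_\zeta$ has an extension in $L^q_\zeta$.

\begin{lemma}\label{extend}
Let $\zeta\leq\eta$, $p\in P_\eta$, $q\in P_\zeta$ and $q\geq p\upr\zeta$. Then there is $p'\geq p$ with $p'\upr\zeta=q$. In particular, $P_\zeta$ is a complete subforcing of $P_\eta$.
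\end{lemma}

\begin{proof}
Set $\gamma^{p'}=\gamma^q$ and $a^{p'}=a^q\cup a^p$. Define the coordinates $\zeta'\in a^p\setminus\zeta$ by recursion. Extend each $x\in L^p_{\zeta'}$ by zeros to length $\gamma^q$, and label the resulting node by an extension of $\varphi^p_{\zeta'}(x)$ in $R(p'\upr\zeta')$. Requirement 2 holds, since $p'\upr\zeta'\geq p\upr\zeta'$ and $\dot E_{\zeta'}$ is forced to be open.
\end{proof}

Call a pair $(p,r)$ \emph{full} if $r\in R(p)$ and, for every $\zeta\in a^p$, each member of $L^p_\zeta$ is of the form $r(\zeta,i)$. Let $S_\eta$ be the set of full pairs with $p\in P_\eta$, ordered coordinatewise. A label uses fewer than $\kappa$ indices $i$, so:
\begin{equation}\label{fill}
\text{if $r\in R(p)$ and $q\geq p$, then $(q,r')$ is full for some $r'\geq r$.}
\end{equation}

The nodes mentioned in a label carry labels of their own, which mention further nodes, and so on. Let us keep track of them. A \emph{path ending in $\zeta_n$} is a sequence $\pi=\la(\zeta_0,i_0),\dots,(\zeta_n,i_n)\ra$ with $\zeta_0>\dots>\zeta_n$. Given $r\in R(p)$, set
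$$x_0=r(\zeta_0,i_0),\qquad x_{m+1}=\varphi^p_{\zeta_m}(x_m)(\zeta_{m+1},i_{m+1}).$$
If all these values exist, say that $\pi$ is \emph{defined at} $(p,r)$, and set $\pi(p,r)=x_n\in L^p_{\zeta_n}$. Fewer than $\kappa$ paths are defined at $(p,r)$. If $q\geq p$ and $s\in R(q)$ extends $r$, then each of them is defined at $(q,s)$, and $\pi(q,s)\supseteq\pi(p,r)$.

\begin{lemma}\label{closed}
$S_\eta$ is $\kappa$-closed. Moreover, let $\la(p_\xi,r_\xi)\mid\xi<\delta\ra$ be increasing in $S_\eta$, where $\delta<\kappa$ is a limit ordinal. Then it has an upper bound $(p,r)$ such that every $x\in L^p_\zeta$ extends $\pi(p_\xi,r_\xi)$ for all large $\xi<\delta$, for some path $\pi$ ending in $\zeta$.
\end{lemma}

\begin{proof}
Write $\gamma_\xi=\gamma^{p_\xi}$. Set $\gamma^p=\sup_\xi\gamma_\xi$ and $a^p=\bigcup_\xi a^{p_\xi}$. Call a path \emph{active} if it is defined at some $(p_\xi,r_\xi)$. For an active $\pi$, let $x_\pi\in{}^{\gamma^p}2$ be the union of the nodes $\pi(p_\xi,r_\xi)$. Set
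$$L^p_\zeta=\{x_\pi\mid\pi\text{ is active and ends in }\zeta\}.$$
If $\zeta\in a^{p_\xi}$, then
$$\{x\upr\gamma_\xi\mid x\in L^p_\zeta\}=L^{p_\xi}_\zeta.$$
Indeed, the inclusion $\subseteq$ holds since the conditions $p_\xi$ increase. The inclusion $\supseteq$ follows from fullness, using paths of length one.

For $x\in L^p_\zeta$, let $\varphi^p_\zeta(x)$ be the limit of the labels $\varphi^{p_\xi}_\zeta(x\upr\gamma_\xi)$. Suppose that $x=x_\pi$ and $(\zeta',i)\in\dom(\varphi^p_\zeta(x))$. Then $\pi'=\pi^\frown\la(\zeta',i)\ra$ is active and
$$\varphi^p_\zeta(x)(\zeta',i)=x_{\pi'}\in L^p_{\zeta'}.$$
Hence $\varphi^p_\zeta(x)\in R(p\upr\zeta)$.

We check by induction on $\zeta\leq\eta$ that $p\upr\zeta$ is a condition above every $p_\xi\upr\zeta$. Only requirement 2 at a coordinate $\zeta\in a^p$ needs an argument. Let $x\lex y$ be in $L^p_\zeta$. For $\xi$ large enough, $x\upr\gamma_\xi\lex y\upr\gamma_\xi$, and so $p_\xi\upr\zeta$ forces that the pair of labels of these two nodes is in $\dot E_\zeta$. By openness, $p\upr\zeta$ forces that $(\varphi^p_\zeta(x),\varphi^p_\zeta(y))\in\dot E_\zeta$. In the same way it forces that all values of $\varphi^p_\zeta$ are in $\fld(\dot E_\zeta)$.

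Finally, the limit of the labels $r_\xi$ belongs to $R(p)$. Extend it by \eqref{fill} to obtain $r$.
\end{proof}

\begin{corollary}\label{basic}
Let $\eta\leq\kappa^+$.
\begin{enumerate}
\item $P_\eta$ is $\kappa$-distributive.
\item Suppose that $\delta<\kappa$ and $p\Vdash\dot r_\xi\in R_\eta$ for $\xi<\delta$. Then there are $q\geq p$ and $r_\xi\in R(q)$ such that $q\Vdash r_\xi\geq\dot r_\xi$ for all $\xi<\delta$.
\item For $\zeta<\eta$ and $\alpha<\kappa$, the set of $p$ with $\zeta\in a^p$ and $\gamma^p\geq\alpha$ is dense.
\item $S_\eta$ is dense in $P_\eta*R_\eta$.
\item If $\eta<\kappa^+$, then a dense subset of $P_{\eta+1}$ is isomorphic to a dense subset of $P_\eta*Q(\dot E_\eta)$. In particular, $Q(\dot E_\eta)$ is forced to be $\kappa$-distributive.
\end{enumerate}
\end{corollary}

\begin{proof}
1. Using \eqref{fill} and Lemma \ref{closed}, build an increasing sequence in $S_\eta$ whose first coordinates meet the given dense open sets one after another, and take an upper bound.

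2. By item 1 we may assume that $p$ decides every $\dot r_\xi$. Let $x$ be the value of one of these labels at $(\zeta,i)$. By the definition of $T_\zeta$, the set of $q$ such that $\zeta\in a^q$ and $x$ has an extension in $L^q_\zeta$ is dense open above $p$. Pick $q$ in all these sets.

3. The height can be increased by Lemma \ref{extend}, applied to $P_0$. Suppose that $\zeta\notin a^p$. By item 2 there are $q\geq p\upr\zeta$ and $r\in R(q)$ with $q\Vdash r\in\fld(\dot E_\zeta)$. Add to $q$ the coordinate $\zeta$, consisting of one node labelled by $r$, and apply Lemma \ref{extend}.

4. This follows from item 2 and \eqref{fill}.

5. Consider the order embedding $p\mapsto(p\upr\eta,\varphi^p_\eta)$, defined when $\eta\in a^p$. Let $(q,\dot\varphi)$ be given. Extending $q$, we may assume that it decides $\dom(\dot\varphi)$ to be $L\subseteq{}^\gamma2$, that $\gamma^q\geq\gamma$, and that it forces $r_x\geq\dot\varphi(x)$ for some labels $r_x\in R(q)$, $x\in L$. Extend each $x\in L$ by zeros to length $\gamma^q$ and label it by $r_x$. This gives a condition of $P_{\eta+1}$ whose image extends $(q,\dot\varphi)$.
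\end{proof}

The next lemma shows that no path is forced to follow a single branch.

\begin{lemma}\label{split}
Let $p\in P_\eta$ and $r^0,r^1\in R(p)$. Suppose that $\pi$ is defined at $(p,r^0)$ and at $(p,r^1)$. Then there are $q\geq p$ and $s^0,s^1\in R(q)$ such that $s^0\geq r^0$, $s^1\geq r^1$ and $\pi(q,s^0)\neq\pi(q,s^1)$.
\end{lemma}

\begin{proof}
We use induction on the length of $\pi$, for all $\eta$ at once. It is enough to treat the case $r^0=r^1=r$. Indeed, if $r^0$ has two extensions in $R(q)$ with different values, pick any $s^1\geq r^1$ in $R(q)$. One of the two can then serve as $s^0$.

Write $\pi=\la(\zeta,i)\ra^\frown\pi'$, where $\pi'$ may be empty. Let $x=r(\zeta,i)$. Since $\dot E_\zeta$ is forced to be a splitting relation, Corollary \ref{basic} gives $p'\geq p\upr\zeta$ in $P_\zeta$ and $u^0,u^1\in R(p')$ such that
$$\gamma^{p'}>\gamma^p,\qquad u^0,u^1\geq\varphi^p_\zeta(x),\qquad p'\Vdash(u^0,u^1)\in\dot E_\zeta.$$
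If $\pi'$ is nonempty, then by induction we may also assume that $\pi'(p',u^0)\neq\pi'(p',u^1)$.

Add the coordinate $\zeta$ to $p'$ as follows. For $e<2$, let $x^e$ be $x^\frown\la e\ra$ extended by zeros to length $\gamma^{p'}$, and label it by $u^e$. Extend every other $y\in L^p_\zeta$ by zeros, and label it by an extension of $\varphi^p_\zeta(y)$ in $R(p')$. Requirement 2 holds for the pair $x^0,x^1$ by the choice of $u^0,u^1$, and for the other pairs by openness.

We have obtained an extension of $p\upr(\zeta+1)$. Continue it to $q\geq p$ by Lemma \ref{extend}. Choose $s^e\geq r$ in $R(q)$ with $s^e(\zeta,i)=x^e$. Then $\pi(q,s^e)$ is $x^e$ if $\pi'$ is empty, and is $\pi'(p',u^e)$ otherwise.
\end{proof}

\begin{lemma}\label{resurrect}
Let $1\leq\eta<\kappa^+$ and let $G_\eta\subseteq P_\eta$ be generic. Then, in $W=V[G_\eta]$, the forcing $R_\eta$ satisfies the assumptions of Theorem \ref{onestep}.
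\end{lemma}

\begin{proof}
Both $S_\eta$ and $R_\eta$ have cardinality $\kappa$. The forcing $S_\eta$ is $\kappa$-closed, and it is atomless by Corollary \ref{basic}(3), Lemma \ref{split} and \eqref{fill}.

Any such forcing $\{s_\xi\mid\xi<\kappa\}$ is equivalent to $\Cohen(\kappa)$. Recall the reason. One builds successively finer maximal antichains $A_\xi$, $\xi<\kappa$, such that each member of $A_\xi$ extends $s_\xi$ or is incompatible with it, and each branch through the earlier antichains has $\kappa$ upper bounds in $A_\xi$. Their union is dense and is isomorphic to the set of sequences of successor length in ${}^{<\kappa}\kappa$.

By Corollary \ref{basic}(4), every extension of $W$ by $R_\eta$ is therefore an extension of $V$ by $\Cohen(\kappa)$. In particular, $\kappa$ is weakly compact in it. The same applies to $R_\eta\times R_\eta$, which is isomorphic to $R_\eta$: just divide the indices $i<\kappa$ into two sets of cardinality $\kappa$.

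It remains to check distributivity. Let $W'$ be either $W$ or an extension of $W$ by $R_\eta$. Let $r\in R_\eta$, and let $\la D_\xi\mid\xi<\delta\ra\in W'$ be dense open sets, where $\delta<\kappa$. Take $g\subseteq R_\eta$ generic over $W'$ with $r\in g$, and pick $r_\xi\in g\cap D_\xi$. The sequence of these labels is in $V$, since $W'[g]$ is a Cohen extension of $V$. For every $(\zeta,i)$, the values at $(\zeta,i)$ of the members of $g$ form a cofinal branch of $T_\zeta$. So the coordinatewise union of $r$ and the labels $r_\xi$ belongs to $R_\eta$. It extends $r$ and lies in every $D_\xi$.
\end{proof}

\begin{lemma}\label{aron}
$P_{\kappa^+}$ forces that $T_0$ is a $\kappa$-Aronszajn tree.
\end{lemma}

\begin{proof}
By Corollary \ref{basic}, $\kappa$ remains inaccessible and $T_0$ is a $\kappa$-tree. Suppose that $p_0$ forces that $\dot b\in{}^\kappa2$ is a branch of $T_0$. We may assume that $0\in a^{p_0}$. Pick $r_0$ such that $(p_0,r_0)$ is full.

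Let $(p,r)\geq(p_0,r_0)$ be full, and let $\pi$ be defined at it. We claim that there is a full $(p',r')\geq(p,r)$ with
$$p'\Vdash\pi(p',r')\not\subseteq\dot b.$$
Take $q,s^0,s^1$ as in Lemma \ref{split}, for $r^0=r^1=r$. Let $p'\geq q$ decide $\dot b\upr\gamma^q$. The decided value differs from $\pi(q,s^e)$ for some $e<2$. Choose $r'\geq s^e$ by \eqref{fill}.

The displayed property passes to stronger pairs. So, using the closure of $S_{\kappa^+}$, we can build an increasing sequence $\la(p_n,r_n)\mid n<\omega\ra$ such that $p_{n+1}\Vdash\pi(p_{n+1},r_{n+1})\not\subseteq\dot b$ for every path $\pi$ defined at $(p_n,r_n)$. Let $(p,r)$ be the upper bound given by Lemma \ref{closed}. Then $p$ forces that no member of $L^p_0$ is an initial segment of $\dot b$. But it also forces that $L^p_0$ is a level of $T_0$. Contradiction.
\end{proof}

\begin{lemma}\label{cc}
$P_{\kappa^+}$ satisfies the $\kappa^+$-c.c.
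\end{lemma}

\begin{proof}
Let conditions $p_\eta$ be given, for $\eta<\kappa^+$ of cofinality $\kappa$. Each $p_\eta\upr\eta$ belongs to $P_\zeta$ for some $\zeta<\eta$, and $|P_\zeta|=\kappa$. By Fodor's lemma there are $\eta<\eta'$ with $p_\eta\upr\eta=p_{\eta'}\upr\eta'$ and $p_\eta\in P_{\eta'}$. Then $p_\eta\geq p_{\eta'}\upr\eta'$, and so $p_\eta,p_{\eta'}$ are compatible by Lemma \ref{extend}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iter}]
We now choose the names $\dot E_\eta$. We have $R_0=\{\emptyset\}$, and we take $E_0=R_0\times R_0$. At a stage $1\leq\eta<\kappa^+$, we are given a $P_\eta$-name $\dot c_\eta$ for a coloring of $[\kappa]^2$ by fewer than $\kappa$ colors. By Lemma \ref{resurrect}, Theorem \ref{onestep} applies to $R_\eta$ and $\dot c_\eta$ in the extension by $P_\eta$. Let $\dot E_\eta$ name the relation which it provides. By Corollary \ref{basic}(5), $P_{\eta+1}$ adds a set of cardinality $\kappa$ on whose pairs $\dot c_\eta$ takes at most two values.

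By Lemma \ref{cc}, every coloring in the final model has a nice $P_\eta$-name for some $\eta<\kappa^+$. By GCH there are $\kappa^+$ such names. So the usual bookkeeping ensures that every coloring is treated at some stage. Corollary \ref{basic}(1) and Lemmas \ref{aron} and \ref{cc} give the remaining assertions.
\end{proof}

\section{On chain conditions and fresh sets}

We show here, in ZFC, that the first item of Theorem \ref{main} implies the other two.

\begin{proposition}\label{knaster}
Suppose that $\kappa\to[\kappa]^2_3$. Then every $\kappa$-c.c.\ forcing is $\kappa$-Knaster.
\end{proposition}

\begin{proof}
This is clear if $\kappa$ is weakly compact. Otherwise there is an Aronszajn tree $T\subseteq{}^{<\kappa}2$. Pick $x_\alpha\in T$ of length $\alpha$, for $\alpha<\kappa$. Set $\alpha\prec\beta$ iff $x_\alpha$ precedes $x_\beta$ lexicographically, where a node precedes its extensions.

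There is no $X\in[\kappa]^\kappa$ on which $\prec$ agrees with $<$ or with $>$. For otherwise each sequence $\la x_\alpha\upr\gamma\mid\alpha\in X\setminus\gamma\ra$ would be monotone, hence eventually constant, and the eventual values would form a cofinal branch.

It follows that every $X\in[\kappa]^\kappa$ contains a point with $\kappa$ many $\prec$-predecessors and $\kappa$ many $\prec$-successors in $X$. Indeed, if $\kappa$ points of $X$ had fewer than $\kappa$ predecessors each, we could choose among them, by recursion, a $\kappa$-sequence increasing in both $<$ and $\prec$. The argument for successors is symmetric.

Now let $P$ be $\kappa$-c.c., and let $p_\alpha\in P$ for $\alpha<\kappa$. Color a pair $\alpha<\beta$ by the truth values of ``$\alpha\prec\beta$'' and of ``$p_\alpha,p_\beta$ are compatible''. Apply $\kappa\to[\kappa]^2_3$ twice, the first time with two of the four colors identified. We get $X\in[\kappa]^\kappa$ on which at most two colors occur. Both truth values of the first statement occur on $X$. So, on $X$, the second truth value is a function of the first.

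If this function is constant, then the conditions $p_\alpha$, $\alpha\in X$, are pairwise compatible by the $\kappa$-c.c., and we are done. Otherwise, reversing $\prec$ if necessary, we have for all $\alpha<\beta$ in $X$:
$$p_\alpha,p_\beta\text{ are compatible}\iff\alpha\prec\beta.$$
Pick $z\in X$ with $\kappa$ points of $X$ on each side. Choose $\alpha_\xi,\beta_\xi\in X$, for $\xi<\kappa$, such that $\alpha_\xi\prec z\prec\beta_\xi$, and $\alpha_\xi<\beta_\xi<\alpha_{\xi'}$ whenever $\xi<\xi'$. Let $q_\xi$ be a common extension of $p_{\alpha_\xi}$ and $p_{\beta_\xi}$. If $\xi<\xi'$, then $\beta_\xi<\alpha_{\xi'}$ and $\alpha_{\xi'}\prec\beta_\xi$, so $q_\xi$ and $q_{\xi'}$ are incompatible. This contradicts the $\kappa$-c.c.
\end{proof}

A product of two $\kappa$-Knaster forcings is $\kappa$-Knaster, so (b) implies (c). The next argument uses the tree of possible initial segments from \cite[Theorem 4.1]{GK}.

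\begin{proposition}\label{fresh}
If a $\kappa$-c.c.\ forcing adds a fresh subset to $\kappa$, then there is a $\kappa$-Suslin tree.
\end{proposition}

\begin{proof}
Let $p$ force that $\dot f$ is the characteristic function of a fresh set. Then
$$T=\{x\in{}^{<\kappa}2\mid\exists q\geq p\ \ q\Vdash x\subseteq\dot f\}$$
is a $\kappa$-tree, and by the $\kappa$-c.c.\ it has no antichain of cardinality $\kappa$. Let $b\in{}^\kappa2$. We have $p\Vdash\dot f\neq b$. By the $\kappa$-c.c., there is $\gamma<\kappa$ such that $p\Vdash\dot f\upr\gamma\neq b\upr\gamma$. So $b$ is not a branch of $T$.
\end{proof}

Conversely, it is well known that a normal $\kappa$-Suslin tree is a $\kappa$-c.c.\ forcing which adds a fresh subset to $\kappa$, and that its square is not $\kappa$-c.c.

\begin{proof}[Proof of Theorem \ref{main}]
Prepare the ground model as at the beginning of Section 3, and apply Theorem \ref{iter}. A $\kappa$-distributive, $\kappa^+$-c.c.\ forcing of cardinality $\kappa^+$ preserves cofinalities, GCH and the inaccessibility of $\kappa$. In the extension $\kappa$ is not weakly compact, and item 1 holds.

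By Proposition \ref{knaster}, every $\kappa$-c.c.\ forcing is $\kappa$-Knaster there. Suppose that a full support product of $\rho<\kappa$ many $\kappa$-c.c.\ forcings has an antichain of cardinality $\kappa$. Color each pair from it by a coordinate at which the two conditions are incompatible. By item 1, a product of at most two of the factors already has an antichain of cardinality $\kappa$, which is impossible. This proves item 2.

A $\kappa$-Suslin tree is $\kappa$-c.c.\ and not $\kappa$-Knaster. So there is none, and item 3 follows from Proposition \ref{fresh}.
\end{proof}

\begin{corollary}
The following are equiconsistent over ZFC.
\begin{enumerate}
\item There is a weakly compact cardinal.
\item There is an inaccessible $\kappa$ which is not weakly compact and satisfies $\kappa\to[\kappa]^2_3$.
\item There is a regular $\lambda>\aleph_1$ which is not weakly compact and for which the $\lambda$-c.c.\ is productive.
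\end{enumerate}
\end{corollary}

\begin{proof}
Given 1, apply Theorem \ref{main} over $L$ to get 2. Statement 2 implies 3 by Proposition \ref{knaster}. A cardinal as in 3 is weakly compact in $L$, by Rinot \cite{Rin}.
\end{proof}

\section{No Suslin trees in a Radin extension}

Statement (d) does not even imply that $\kappa$ is Mahlo. We use the model in which Woodin obtained the failure of $\diamondsuit_\kappa$ (see \cite{BN}). Lemma \ref{dominate} below is a variant of his counting argument. Domination properties of this kind were studied by Ben-Neria and Zhang \cite{BZ}.

\begin{theorem}\label{radin}
Suppose that $2^\kappa=\kappa^{++}$, and that $j:V\to M$ is an elementary embedding with critical point $\kappa$ and $V_{\kappa+2}\subseteq M$. Let $u$ be the measure sequence of length $\kappa^+$ derived from $j$, i.e.\ $u(0)=\kappa$ and $u(\tau)=\{A\subseteq V_\kappa\mid u\upr\tau\in j(A)\}$ for $0<\tau<\kappa^+$. Let $G$ be generic for the Radin forcing $\Rad_u$.

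Then, in $V[G]$, $\kappa$ is inaccessible and not Mahlo, and there are no $\kappa$-Suslin trees.
\end{theorem}

For a measure sequence $v$, write $\kappa(v)=v(0)$, and let $\mathcal F(v)$ be the intersection of its measures. Restricting to a set in $\mathcal F(u)$, we assume that every $v\neq u$ under consideration has length less than $\kappa(v)^+$. Let $\la v_\gamma\mid\gamma\in C\ra$ be the generic sequence, where $\kappa(v_\gamma)=\gamma$, and set $v_\kappa=u$. Let $C'$ be the set of limit points of the club $C$ below $\kappa$. These are the points $\gamma$ for which $v_\gamma$ has length greater than one. We use the following standard facts, see \cite[Section 5]{Git}.
\begin{enumerate}
\item[(R1)] $\Rad_v$ is $\kappa(v)^+$-c.c., has cardinality at most $2^{\kappa(v)}$, and preserves cardinals.
\item[(R2)] For $\beta\in C'\cup\{\kappa\}$, $G$ induces a generic $G_\beta\subseteq\Rad_{v_\beta}$. If $A\in\mathcal F(v_\beta)$, then $v_\gamma\in A$ for all large $\gamma\in C\cap\beta$.
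\item[(R3)] Above a condition $\la(w,V_{\kappa(w)}),(v,B)\ra$, the forcing $\Rad_v$ is the product of $\Rad_w$ and of $\Rad_v$ above $\la(v,B)\ra$. Any statement about the second factor can be decided by shrinking $B$.
\item[(R4)] $\kappa$ remains inaccessible, since the length of $u$ has cofinality $\kappa^+$. Every $\beta\in C'$ becomes singular, since the length of $v_\beta$ is less than $\beta^+$.
\end{enumerate}

\begin{lemma}\label{capture}
Let $v$ be of length greater than one. For every $w\in V_{\kappa(v)}$ of length greater than one, let $\dot x_w$ be an $\Rad_v$-name for a subset of $\kappa(w)^{++}$. Then there are $\Rad_w$-names $\dot y_w$ such that $\Rad_v$ forces that $\dot x_w=\dot y_w$, for all such $w$ in a final segment of the generic sequence.
\end{lemma}

\begin{proof}
Fix $w$ and factor the forcing as in (R3). For $a\in\Rad_w$ and $\xi<\kappa(w)^{++}$, consider the statement ``there is $b$ in the generic set of the second factor such that $(a,b)\Vdash\xi\in\dot x_w$''. There are fewer than $\kappa(v)$ such statements, so a single $B_w\in\mathcal F(v)$ decides all of them. Let $\dot y_w$ consist of the pairs $(\check\xi,a)$ for which the decision is positive. Then $p_w=\la(w,V_{\kappa(w)}),(v,B_w)\ra$ forces $\dot x_w=\dot y_w$.

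Every generic set contains a condition whose top measure one set is included in the diagonal intersection of the sets $B_w$. It then contains $p_w$ for every relevant $w$ in the generic sequence above the stem of this condition.
\end{proof}

\begin{lemma}\label{dominate}
Let $\la f_\beta\mid\beta\in C'\ra\in V[G]$, where $f_\beta\in\prod_{\gamma\in C'\cap\beta}\gamma^{++}$. Then there is $h\in\prod_{\gamma\in C'}\gamma^{++}$ such that, for all large $\beta\in C'$, the set $\{\gamma\in C'\cap\beta\mid f_\beta(\gamma)\geq h(\gamma)\}$ is bounded in $\beta$.
\end{lemma}

\begin{proof}
Each $f_\beta$ is coded by a subset of $\beta$. By Lemma \ref{capture} for $u$, there is in $V$ a sequence of $\Rad_v$-names $\dot f_v$ such that $f_\beta$ is the interpretation of $\dot f_{v_\beta}$ by $G_\beta$, for all large $\beta\in C'$. We may assume that each $\dot f_v$ is forced to lie in the corresponding product.

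Apply Lemma \ref{capture} to $v$ and the names $\dot f_v(\kappa(w))$, and then use the chain condition of $\Rad_w$. We get a sequence $\vec g=\la g_v\ra_v$ in $V$ such that $g_v(w)<\kappa(w)^{++}$ for all measure sequences $w\in V_{\kappa(v)}$, and, for all large $\beta\in C'$,
$$f_\beta(\gamma)\leq g_{v_\beta}(v_\gamma)\quad\text{for all $\gamma\in C'\cap\beta$ outside a bounded subset of $\beta$.}$$

Work in $V$. Set $g^\tau=j(\vec g)_{u\upr\tau}$ for $1<\tau<\kappa^+$. The ordinals $j(g^\tau)(u\upr\sigma)$, for $0<\sigma<\tau<\kappa^+$, are below $\kappa^{++}$. Pick $\zeta<\kappa^{++}$ above all of them.

Fix functions $e_\gamma:\mathcal P(\gamma)\to\gamma^{++}$, $\gamma<\kappa$, which are onto whenever possible. The model $M$ computes $\kappa^{++}$ correctly and satisfies $2^\kappa=\kappa^{++}$. So $\zeta=j(\vec e)_\kappa(z)$ for some $z\subseteq\kappa$. Set $h(\gamma)=e_\gamma(z\cap\gamma)$. Then $j(h)(\kappa)=\zeta$, and hence
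$$\{w\in V_\kappa\mid g^\tau(w)<h(\kappa(w))\}\in\mathcal F(u\upr\tau),\quad\text{for }1<\tau<\kappa^+.$$
By the definition of $u(\tau)$, it follows that $\mathcal F(u)$ contains the set of all $v$ which either have length one or satisfy
$$\{w\in V_{\kappa(v)}\mid g_v(w)<h(\kappa(w))\}\in\mathcal F(v).$$
Now apply (R2), first at $\kappa$ and then at $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radin}]
By (R4), $\kappa$ is inaccessible and not Mahlo in $V[G]$. Suppose that $T\in V[G]$ is a $\kappa$-Suslin tree. Write $T(\gamma)$ for its level $\gamma$, and $T({<}\gamma)$ for the union of the lower levels. We may assume that every node has extensions on all higher levels.

By Kurepa's lemma, a tree of height $\kappa$ whose levels have cardinality less than a fixed $\mu<\kappa$ has a cofinal branch. So, for every $\gamma\in C'$, there is $\gamma^*\in(\gamma,\kappa)$ such that each node of $T(\gamma)$ has at least $\gamma^{++}$ extensions in $T(\gamma^*)$. Fix $d_\gamma:T(\gamma^*)\to\gamma^{++}$ which takes all values above each node of $T(\gamma)$.

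Let $D\subseteq C'$ be a club of points $\beta$ such that $|T({<}\beta)|=\beta$ and $\gamma^*<\beta$ for all $\gamma\in C'\cap\beta$. For $\beta\in D$ and $y\in T({<}\beta)$, pick $b_{\beta,y}\in T(\beta)$ above $y$. For $\gamma<\beta$ in $D$, set
$$f_\beta(\gamma)=\sup\{d_\gamma(b_{\beta,y}\upr\gamma^*)\mid y\in T({<}\gamma)\}<\gamma^{++}.$$
Set $f_\beta(\gamma)=0$ in all other cases. Let $h$ be given by Lemma \ref{dominate}. Removing an initial segment of $D$, we may assume that the conclusion of the lemma holds for every $\beta\in D$. Consider the downward closed set
$$S=\{y\in T\mid d_\gamma(y\upr\gamma^*)\leq h(\gamma)\text{ for all }\gamma\in D\text{ such that }\gamma^*\leq{\rm ht}(y)\}.$$

Let us show by induction that $S$ meets $T(\beta)$ for every $\beta\in D$. This is trivial for $\min(D)$. Suppose that $S$ meets $T(\gamma)$. Passing to an extension on which $d_\gamma$ vanishes, we see that $S$ meets $T(\gamma^*)$, and so it meets $T(\beta)$ for the next point $\beta$ of $D$. Suppose that $\beta$ is a limit point of $D$. Pick $\gamma_0\in D\cap\beta$ above which $f_\beta<h$, and pick $y\in S\cap T(\gamma_0^*)$. Then $y\in T({<}\gamma)$ for all $\gamma\in D$ above $\gamma_0$, and therefore $b_{\beta,y}\in S$.

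For every $\gamma\in D$, choose $z_\gamma\in T(\gamma^*)$ above a node of $S\cap T(\gamma)$, with $d_\gamma(z_\gamma)>h(\gamma)$. If $\gamma<\beta$ are in $D$, then $z_\beta\upr\gamma^*\in S$ and $z_\gamma\notin S$. So $\{z_\gamma\mid\gamma\in D\}$ is an antichain of cardinality $\kappa$. Contradiction.
\end{proof}

\end{document}
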